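\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title[Dispersion for the Einstein--Klein--Gordon equations]{Large data dispersion for the spherically symmetric Einstein--Klein--Gordon equations: the generic potential case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the final state of the non-collapsing solutions of the spherically symmetric Einstein--Klein--Gordon equations (EKG) for a real scalar field with a generic potential. For a dense $G_\delta$ set of smooth, positive, massive potentials, a global solution of finite mass converges uniformly to Minkowski space, provided that $2m/r$ stays away from $1$ and that the field and its time derivative stay bounded at the center. The data need not be small, and no decay is assumed beyond finiteness of the mass. In particular, these potentials admit no oscillatons, of any amplitude or period.
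\end{abstract}
\maketitle

\section{Introduction}

The Einstein--Klein--Gordon equations (EKG), \eqref{EKG}, describe a massive scalar field moving in its own gravitational field. They are used to model axion stars and scalar dark matter (see e.g. \cite{Fodor} and references therein). Seidel and Suen \cite{SS} found numerically that a real field can form localized, apparently time-periodic stars, now called \emph{oscillatons}. Unstable oscillatons also appear at the threshold of black hole formation \cite{BCG}. Later formal and numerical computations indicated that these stars lose mass through radiation which is exponentially small in their amplitude \cite{Page}, \cite{FFM}, \cite{GFF}. One therefore expects that a real field which does not collapse must eventually disperse. This is false for a complex field, which can form boson stars \cite{BW}.

The massless problem in spherical symmetry is well understood. Christodoulou proved that small data disperse \cite{Chr1}, and that a positive final Bondi mass forces a black hole to form \cite{Chr2}. Luk and Oh \cite{LO} obtained sharp decay rates for large solutions under a qualitative local scattering assumption. For massive fields, dispersion is known for data which are small in weighted norms, even without symmetry (see \cite{LM}, \cite{IP}). For large spherically symmetric data, LeFloch, Mena and Nguyen \cite{LMN} constructed global generalized solutions, and left their qualitative behavior open. Bi\v{c}\'ak, Scholtz and Tod \cite{BST} proved that time-periodic scalar field spacetimes which are analytic at null infinity are stationary. As they point out, massive fields do not have this analyticity. To our knowledge, neither dispersion of the large non-collapsing solutions nor nonexistence of oscillatons was known for any massive potential.

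On flat space the corresponding objects are breathers. It is known that the sine-Gordon breather does not survive perturbations \cite{BMW}, \cite{Denzler}, that small breathers generically do not exist \cite{GGSZ}, and that linear bound states are destroyed by nonlinear resonance \cite{Sigal}, \cite{SW}. These results are perturbative. Komech \cite{Komech} conjectured that for \emph{generic} Hamiltonian wave equations all finite energy solutions are attracted to stationary states, up to the symmetries of the equation.

In this paper we prove a statement of this kind for the EKG. The main obstacle is that the radiation of an oscillaton is too weak to be estimated from below, and a general solution has no known frequency about which one could expand. We work instead with the class of all possible late-time limits. A momentum estimate shows that these limits carry little kinetic energy at large radius. This forces them to be smooth there, in spite of the long range of gravity. For this step we separate incoming from outgoing waves, an idea of Enss \cite{Enss} which Tao \cite{Tao} applied to the non-radiating part of a nonlinear wave. By the category argument of Fort \cite{Fort}, every such limit for a generic potential persists when the potential is perturbed. We add to the potential a small, rapidly oscillating term. It emits a wave wherever a light ray is tangent to a level set of the field. Such waves could cancel along the ray, but we show that the first and last points of emission then impose incompatible conditions. Hence the limiting field is constant at the center. A time-dependent version of Sudarsky's identity \cite{Sud}, in the spirit of Morawetz \cite{Mor}, then shows that it vanishes.

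Section 2 contains the equations and the notation, and the results are stated in section 3. In section 4 we construct the late-time limits and prove their regularity. The perturbation argument is carried out in section 5. Dispersion is deduced in section 6, and oscillatons are treated in section 7.

\section{Preliminaries}

We consider, for a real field $\phi$,
\begin{equation}\label{EKG}
\mathrm{Ric}-\tfrac12 Rg=2\,d\phi\otimes d\phi-\big(|\nabla\phi|_g^2+2V(\phi)\big)g,\qquad \Box_g\phi=V'(\phi).
\end{equation}
The potential belongs to
$$\cV=\{V\in C^\infty(\R):\ V(0)=V'(0)=0,\ V''(0)=1,\ V(\zeta)>0\text{ for }\zeta\ne0\}.$$
Spaces $C^\infty$ carry the topology of locally uniform convergence of all derivatives. Since $\cV$ is a $G_\delta$ subset of $C^\infty(\R)$, it is a Baire space. All statements and proofs remain unchanged if $\cV$ is replaced by its subset of even potentials.

We write the metric as
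$$g=-N^2A\,dt^2+A^{-1}dr^2+r^2g_{S^2},\qquad A=1-\frac{2m}{r}>0,\qquad N(t,0)=A(t,0)=1.$$
Thus $m$ is the Hawking mass and $t$ is proper time at the center. A solution is \emph{smooth} if $\phi,A,N$ extend to smooth functions which are even in $r$. With $c=NA$, $\Phi=\phi_r$ and $\Pi=\phi_t/c$, we have
\begin{equation}\label{polar}
\begin{aligned}
&m_r=r^2\big(\tfrac12A(\Pi^2+\Phi^2)+V\big), && N_r=rN(\Pi^2+\Phi^2),\\
&\Phi_t=(c\Pi)_r, && \Pi_t=r^{-2}(r^2c\Phi)_r-NV',
\end{aligned}
\end{equation}
and hence $c_r=2N(m/r^2-rV)$.

\begin{definition}
A smooth solution on $t\geq0$, $r\ge 0$ is \emph{non-collapsing} if, for some $\Lambda<\infty$ and all $t,r$,
\begin{equation}\label{H}
m\le\Lambda,\qquad A\ge\Lambda^{-1},\qquad |\phi(t,0)|+|\phi_t(t,0)|\le\Lambda .
\end{equation}
\end{definition}

If $V\to\infty$ at infinity, the last condition says that the central energy density is bounded.

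For such a solution $c\geq\Lambda^{-1}$, and $c$ is bounded on bounded time intervals. Given a point in the causal future of $(t,r)=(0,0)$, let $a$ be the time at which the outgoing light ray through it left the center. Let $b$ be the time at which the incoming ray through it reaches the center. Then $0\le a\le t\le b$ and $g=-\Omega^2da\,db+r^2g_{S^2}$. We put
$$s=\tfrac12(a+b),\qquad y=\tfrac12(b-a),\qquad \psi=r\phi,$$
and extend $\phi,\Omega$ as even functions, and $r,m,\psi$ as odd functions, of $y$. Thus a line $a=\text{const}$ represents a ray which comes in, crosses the center, and goes out. On the \emph{axis} $y=0$ we have $\Omega=2r_b=-2r_a=1$. Moreover,
$$A=-\frac{4r_ar_b}{\Omega^2},\qquad \Phi+\Pi=\frac{\phi_b}{r_b},\qquad \Phi-\Pi=\frac{\phi_a}{r_a}.$$
The system \eqref{EKG} takes the standard double null form
\begin{align}
r_{ab}&=-\tfrac12\Omega^2(m/r^2-rV),\label{req}\\
\psi_{ab}&=\phi\, r_{ab}-\tfrac14\Omega^2rV',\label{psieq}\\
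(\log\Omega)_{ab}&=-\phi_a\phi_b+\tfrac12\Omega^2m/r^3,\label{Oeq}\\
(r_a/\Omega^2)_a&=-r\phi_a^2/\Omega^2,\qquad (r_b/\Omega^2)_b=-r\phi_b^2/\Omega^2,\label{Ray}
\end{align}
which is invariant under reparametrizations of $a$ and of $b$. It implies
\begin{equation}\label{meq}
m_a=r^2(r_aV-2r_b\phi_a^2/\Omega^2),\qquad m_b=r^2(r_bV-2r_a\phi_b^2/\Omega^2).
\end{equation}
We also use $\kappa=r_b/A$ and $\gamma=-r_a/A$. By \eqref{Ray}, $(\log\kappa)_a=r\phi_a^2/r_a$ and $(\log\gamma)_b=r\phi_b^2/r_b$. Thus, for $r>0$,
\begin{equation}\label{kappa}
|(\log\kappa)_a|\le-\frac{2m_a}{rA},\qquad |(\log\gamma)_b|\le\frac{2m_b}{rA}.
\end{equation}

Throughout, $\p^j$ stands for all derivatives of order $j$ in the coordinates in use. We write $f\les g$ for $f\le Cg$, and $f\approx g$ for $f\les g\les f$.

\section{The Statements Of The Main Results}

\begin{theorem}\label{main}
There is a dense $G_\delta$ set $\cG\subset\cV$ such that, for $V\in\cG$, every non-collapsing solution of \eqref{EKG} satisfies
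$$\lim_{t\to\infty}\ \sup_{r\ge0}\big(|\phi|+|A-1|+|N-1|\big)=0 .$$
In particular, $m(t,R)\to0$ as $t\to\infty$ for every $R$.
\end{theorem}

\begin{theorem}\label{osc}
We have the following:
\begin{enumerate}
\item For $V\in\cG$, Minkowski space is the only smooth solution with bounded $m$ which is periodic in $t$. It is also the only non-collapsing solution for which $m(\cdot,r)$ is almost periodic for each $r$.
\item Given $\Lambda$ and $\varepsilon>0$, there is an open dense subset of $\cV$ on which every solution with \eqref{H} satisfies $\limsup_{t\to\infty}\sup_r|\phi|\le\varepsilon$. This subset contains a dense set of polynomials.
\end{enumerate}
\end{theorem}

\begin{remark}
The set $\cG$ does not depend on the solution, and no initial data are excluded, not even those on a threshold of collapse. Thus, for $V\in\cG$, a smooth solution of finite mass which does not disperse must break down in finite central time, become unbounded at the center, or have $\sup 2m/r=1$. The proof gives no rate of decay. It also does not decide whether a prescribed potential, such as $\zeta^2/2$, lies in $\cG$.
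\end{remark}

Theorem \ref{main} combines Proposition \ref{limit}, Theorem \ref{rigid} and Proposition \ref{flat}. Theorem \ref{osc} is proved in section 7.

\section{A Priori Estimates}

In subsections 4.1 and 4.2 we fix $V\in\cV$ and a solution satisfying \eqref{H}. The constants there depend only on $\Lambda$ and $V$, and are locally uniform in $V$.

\subsection{$C^1$ bound}

\begin{lemma}\label{C1}
For $0\le a\le b$ we have
$$\Omega\approx r_b\approx-r_a\approx1,\qquad |\phi|+|\p\phi|+|\p\Omega|\les1 .$$
For all large $t$ we have $N\approx 1$, $|\phi|+|\psi|\les1$ and $\int_0^\infty r^2(\Pi^2+\Phi^2+\phi^2)\,dr\les1$.
\end{lemma}

\begin{proof}
We begin with a continuity argument in a triangle $a_0\le a\le b\le a_0+2y_0$. Suppose that on its part $y\le Y$ we have
$$|\p\phi|\le K,\qquad \tfrac14\le r_b,-r_a\le1,\qquad \tfrac12\le\Omega\le2,$$
and let $y_0$ be so small that $|\phi|\le\Lambda+1$ there. By \eqref{meq}, $\p m=O_K(y^2)$ and $m=O_K(y^3)$. Since $\p\Omega=0$ on the axis, \eqref{Oeq} gives $\p\Omega=O_K(y)$. Then \eqref{req} and \eqref{Ray} give $\p^2r=O_K(y)$, and \eqref{psieq} gives $\p\psi_{ab}=O_K(1)$. On the axis $\psi_{bb}=-\psi_{aa}=\phi_t/2$ and $\psi_{ab}=0$. Hence $|\p^2\psi|\le C\Lambda+O_K(y)$.

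Now write $\phi=(\psi/y)/(r/y)$, where $\psi/y=\int_0^1\psi_y(s,\sigma y)\,d\sigma$, and similarly for $r$. We get $|\p\phi|\le C\Lambda+O_K(y)$ with an absolute constant $C$. Taking $K$ large and then $y_0$ small improves all the assumed bounds. So they hold for $y\le y_0$, uniformly in $a_0$. In particular $r\ge r_0>0$ for $y\ge y_0$.

By \eqref{polar} and \eqref{H}, $\int r^2(\Pi^2+\Phi^2+V)\,dr\les1$. Thus $\phi$ has a limit as $r\to\infty$, this limit is $0$, and $|\phi|\les r^{-1/2}$. Every point with $r\le r_0$ and $t$ large has $a\geq0$. Hence $\phi$ is bounded, and $V(\phi)\approx\phi^2$, in the regions under consideration. This gives $|\psi|\les1$ there, by the Sobolev inequality in $r$, and the statements for large $t$ follow from \eqref{polar}.

Integrating \eqref{kappa} from $y=y_0$ gives $\kappa\approx\gamma\approx1$. Hence $\Omega\approx r_b\approx-r_a\approx1$ and $r\approx y$. By \eqref{psieq}, $\psi_{ab}$ is bounded, so $|\p\psi|\les1+y$ and $|\p\phi|\les1$. Finally, \eqref{meq} bounds $\int r^2\phi_a^2\,da$ and $\int r^2\phi_b^2\,db$ along rays. So the right-hand side of \eqref{Oeq} is integrable along rays, with a uniform bound, and $|\p\Omega|\les1$.
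\end{proof}

\subsection{Momentum bound}

\begin{lemma}\label{mom}
For $\rho\ge2$ and $L\ge1$,
$$\limsup_{t_0\to\infty}\int_{|t-t_0|\le L\rho}\int_\rho^{2\rho}r^2\Phi^2\,dr\,dt\les \rho^{1/2}+L.$$
\end{lemma}

\begin{proof}
From \eqref{polar} we obtain
\begin{align*}
(\Pi\Phi)_t&=\big(\tfrac12c(\Pi^2+\Phi^2)-NV\big)_r+\frac{2c}{r}\Phi^2+\frac{Nm}{r^2}(\Pi^2+\Phi^2),\\
(\Pi\phi)_t&=r^{-2}(r^2c\Phi\phi)_r+c(\Pi^2-\Phi^2)-N\phi V'.
\end{align*}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,\frac12]$, $\chi=1$ on $[3,\infty)$ and $\chi'>0$ on $[1,2]$. Put $q=r^2\chi(r/\rho)$ and
$$P(t,\rho)=-\int_0^\infty\big(q\Phi+\tfrac12q_r\phi\big)\Pi\,dr,\qquad D(t,\rho)=\frac1\rho\int_0^\infty\chi'(r/\rho)\,c\,r^2\Phi^2\,dr .$$
For large $t$, $P$ is bounded by Lemma \ref{C1}. The fluxes are integrable in $r$, so they contribute nothing at infinity, and
$$\p_tP=D+\int_0^\infty\Big[q_rN\big(\tfrac12\phi V'-V\big)-\frac{qNm}{r^2}(\Pi^2+\Phi^2)+\frac{r^2}2\Big(\frac{q_r}{r^2}\Big)_rc\,\Phi\phi\Big]dr .$$
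On the support of $q$ we have $|q_r|\les r^2/\rho$, $|(q_r/r^2)_r|\les\rho^{-2}$ and $|\frac12\phi V'-V|\les|\phi|^3\les\phi^2/\rho$. Thus
\begin{equation}\label{Pt}
\p_tP=D+O(\rho^{-2}).
\end{equation}
By the Cauchy--Schwarz inequality, $|\p_\rho P|\les(D/\rho)^{1/2}+\rho^{-2}$. Hence, along a curve $\rho(t)$ with $|\rho'|=\rho^{-1/2}$,
$$\frac{d}{dt}P(t,\rho(t))\ge-C\rho(t)^{-2}.$$
Given large $t_1<t_2$, take the curve of this kind which starts at $(t_1,\rho)$, rises until the middle of the time interval, and descends to $(t_2,\rho)$. Along it $\int\rho(t)^{-2}dt\le4\rho^{-1/2}$, so $P(t_2,\rho)\ge P(t_1,\rho)-C\rho^{-1/2}$. Therefore
$$\limsup_{t\to\infty}P(t,\rho)-\liminf_{t\to\infty}P(t,\rho)\les\rho^{-1/2}.$$
Now integrate \eqref{Pt} over $|t-t_0|\le L\rho$ and multiply by $\rho$.
\end{proof}

\subsection{Passing to the limit}

\begin{definition}
For $V\in\cV$ and $n\in\mathbb N$, let $K_n(V)$ be the set of triples $z=(\phi,r,\Omega)$ of functions of $(a,b)\in\R^2$ with the following properties. Here $\psi,A,m,\Phi$ are defined by the formulas of section 2.
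\begin{enumerate}
\item[(K1)] The functions $\phi,\Omega$ are Lipschitz and even in $y$, and $r,\psi$ are locally $C^{1,1}$ and odd in $y$. On the axis $\Omega=2r_b=1$. Equations \eqref{req}--\eqref{meq} hold on $\R^2$ in the sense of distributions.
\item[(K2)] We have $n^{-1}\le\Omega,r_b,-r_a\le n$, $\ |\phi|+|\p\phi|+|\p\Omega|+|m|\le n$, and $V(\phi)\ge\phi^2/n$.
\item[(K3)] For all $s_0\in\R$ and $\rho\ge2$,
$$\iint_{|s-s_0|<\rho,\ \rho<r<2\rho}r^2\Phi^2\,da\,db\le n\rho^{1/2}.$$
\end{enumerate}
\end{definition}

For $z\in K_n(V)$, \eqref{meq} gives, with constants depending only on $n$,
\begin{equation}\label{flux}
-m_a\gtrsim r^2(\phi_a^2+\phi^2),\qquad m_b\gtrsim r^2(\phi_b^2+\phi^2),\qquad\text{and hence}\quad |\psi|\les1 .
\end{equation}
On a strip $|y|\le Y$ we have $\p m=O(y^2)$, so $r_{ab}$ and $\psi_{ab}$ are Lipschitz there. Also $\psi_b=-\psi_a=\phi/2$ on the axis. Together with \eqref{Ray}, this gives
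\begin{equation}\label{base}
\|r\|_{W^{2,\infty}}+\|\psi\|_{W^{2,\infty}}+\|\Omega\|_{W^{1,\infty}}\le C\big(n,Y,\|V\|_{C^2[-n,n]}\big)\quad\text{on }|y|\le Y.
\end{equation}

\begin{proposition}\label{limit}
There is $n=n(\Lambda,V)$, which can be chosen locally uniformly in $V$, with the following property. For every solution with \eqref{H} and every sequence $t_i\to\infty$, a subsequence of $(\phi,r,\Omega)(a+t_i,b+t_i)$ converges locally uniformly, together with $m$, to an element of $K_n(V)$.
\end{proposition}

\begin{proof}
By Lemma \ref{C1}, the translates satisfy (K1), (K2), and hence \eqref{base}, on sets which exhaust $\R^2$. Along a subsequence, $\phi$, $\Omega$, $\p r$ and $\p\psi$ converge locally uniformly. So $\p\phi$ and $m/r^3$ converge boundedly off the axis, and the equations pass to the limit. Since $|t-s|\le y\approx r$ and $da\,db\approx dt\,dr$, Lemma \ref{mom} gives (K3).
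\end{proof}

\subsection{Exterior bound}

Fix $z\in K_n(V)$ and $\varepsilon>0$. We work in a region $r>R$ in which $|\phi|<\varepsilon$, and we enlarge $R$ when needed.

By \eqref{req} and $\kappa=-\Omega^2/(4r_a)$, the derivative $(\log\kappa)_b$ is bounded in this region. By \eqref{kappa}, $\kappa=\kappa_\infty(b)(1+O(1/r))$, where $\kappa_\infty\approx1$ is Lipschitz. In the same way $\gamma=\gamma_\infty(a)(1+O(1/r))$. We introduce new null coordinates by
$$du=2\gamma_\infty\,da,\qquad dv=2\kappa_\infty\,db,\qquad \tau=\tfrac12(u+v),\qquad x=\tfrac12(v-u).$$
In this subsection $\Omega$ and $\p$ refer to $(u,v)$. Then
\begin{equation}\label{asym}
\Omega=1+O(1/r),\qquad r_v=\tfrac12+O(1/r),\qquad r_u=-\tfrac12+O(1/r).
\end{equation}
We take $R\geq 10$ so large that $|r_x-1|+|r_\tau|\le10^{-2}$ for $r>R$. Equation \eqref{psieq} becomes
\begin{equation}\label{KG}
\psi_{\tau\tau}-\psi_{xx}+\psi=F:=(1-\Omega^2)\psi-\Omega^2\Big(\frac{\psi^2h(\phi)}{r}+\frac{2m\psi}{r^3}\Big),
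\end{equation}
where $h(\zeta)=(V'(\zeta)-\zeta)/\zeta^2-2V(\zeta)/\zeta$ is smooth.

For $\rho\ge R$ we define
$$\|f\|_j=\sup_\tau\sum_{i\le j}\|\p^if(\tau,\cdot)\|_{L^2(\{r>\rho\})}.$$
We define $[f]_j$ in the same way, with the supremum of the $L^2$ norms over unit $x$-intervals in $\{r>\rho\}$. The dependence on $\rho$ is suppressed. By the Sobolev inequality in $x$, for $j\ge1$,
\begin{equation}\label{prod}
\begin{gathered}
{}[fg]_j\les[f]_j[g]_j,\qquad \|fg\|_j\les[f]_j\|g\|_j,\\
\|fg\|_{j-1}\les\min\big([f]_j\|g\|_{j-1},\,[f]_{j-1}\|g\|_j\big).
\end{gathered}
\end{equation}
Put $\delta=1/8$. The following lemma shows that a wave which decays at spatial infinity, uniformly in time, gains one derivative.

\begin{lemma}\label{gain}
Let $w_{\tau\tau}-w_{xx}+w=G$ in $\{r>R\}$. If $\|w\|_0\le\rho^{-\delta}$ and $\|G\|_0\le\rho^{-1-\delta}$ for all $\rho\ge R$, then $\|\p w\|_0\les\rho^{-\delta}$ for all $\rho\ge2R$.
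\end{lemma}

\begin{proof}
After mollifying, we may assume that $w$ is smooth. After a translation, we may assume that the estimate is to be proved at $\tau=0$, and that $r(0,0)=\rho$. Let $\eta=\eta_0(x-\langle\tau\rangle/4)$, where $\langle\tau\rangle=(1+\tau^2)^{1/2}$, and $\eta_0$ is smooth, $0$ on $(-\infty,-3]$ and $1$ on $[-2,\infty)$. Then $r\ge\rho-4+|\tau|/5$ on the support of $\eta$, and $x\le-1+|\tau|/4$ on the support of $\p\eta$.

Let $f\in C_c^\infty(0,\infty)$ with $\|f\|_{L^2}=1$. Let $p$ be a symbol of order zero supported in $\xi\ge1$ or in $\xi\le-1$, and consider the free wave $e=\exp(\pm i\tau\langle D_x\rangle)p(D_x)f$. In one of the half-planes $\tau>0$, $\tau<0$, it moves to the right as $|\tau|$ grows. There the phase of its kernel has $\xi$-derivative $x-x'-|\tau||\xi|/\langle\xi\rangle$. This has size $\gtrsim1+x'+|\tau|$ for $x'>0$ and $(\tau,x)$ in the support of $\p\eta$. Repeated integration by parts in $\xi$ gives $|e|+|\p e|\les\langle\tau\rangle^{-2}$ on that support.

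Multiply the equation by $\eta\, e\,\vartheta(\tau/T)$, where $\vartheta\in C_c^\infty$ equals $1$ near $0$. Integrate over this half-plane and move all derivatives off $w$. The terms with $G$ or with derivatives of $\eta$ are $O(\rho^{-\delta})$. Those with derivatives of $\vartheta$ tend to $0$ as $T\to\infty$, because $\|\eta w(\tau)\|_{L^2}\to0$. Since $\eta_\tau=0$ at $\tau=0$, we obtain
$$\Big|\int_{\tau=0}\eta\,\big(w_\tau\,p(D_x)f\mp iw\,\langle D_x\rangle p(D_x)f\big)\,dx\Big|\les\rho^{-\delta}.$$
For compactly supported $p$ the same bound follows directly, with $T=1$.

Both signs are allowed, so each of the two terms satisfies this bound. In the second term we replace $p$ by $\xi p/\langle\xi\rangle$. We then sum over three symbols which add up to $1$. Since $\eta(0,\cdot)=1$ on the support of $f$, the lemma follows by duality.
\end{proof}

\begin{proposition}\label{ext}
For every $j$ there is $R$ such that $\psi$, $\p r$ and $\log\Omega$ are bounded in $C^j(\{r\ge R\})$, in the coordinates $(u,v)$. The radius and the bounds depend only on $n,j,\varepsilon$ and finitely many derivatives of $V$ on $[-\varepsilon,\varepsilon]$.
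\end{proposition}

\begin{proof}
We prove by induction on $j\ge1$ that, for all large $\rho$,
\begin{equation}\label{Ej}
\|\psi\|_j+[\p r]_{j-1}+[m/r]_j\les1,\quad \|\psi_x\|_{j-1}\les\rho^{-\delta},\quad [\p\log\Omega]_{j-1}\les\rho^{-1-\delta}.
\end{equation}
Let $S$ be the right-hand side of \eqref{Oeq}. It is integrable along rays, so \eqref{asym} implies
\begin{equation}\label{Oint}
(\log\Omega)_v=\int_{-\infty}^uS\,du',\qquad (\log\Omega)_u=-\int_v^\infty S\,dv'.
\end{equation}

\emph{The case $j=1$.} The first bound follows from \eqref{flux}, integrated in $x$, and from $|\p m|/r\les1+|r\p\phi|$. Next, by \eqref{flux},
$$\Big|\int_{-\infty}^u\phi_u\phi_v\,du'\Big|^2\les\int_{-\infty}^u\frac{(r\phi_v)^2}{r^4}\,du'.$$
Integrating over a unit interval in $v$ and using \eqref{flux} again, we get $O(\rho^{-3})$. The same holds with $u$ and $v$ exchanged. Thus $[\p\log\Omega]_0\les\rho^{-3/2}$.

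It remains to estimate $\psi_x$ at a given time $\tau_0$. Let $\eta(x)$ be a cutoff at scale $\rho$ which equals $1$ where $\rho\le r(\tau_0,x)\le2\rho$, and is supported where $\rho/2\le r(\tau_0,x)\le3\rho$. Put $T=\rho^{3/4}$. By \eqref{asym}, $\psi_x=r\Phi+O((|\psi|+|\p\psi|)/r)$. So (K3) gives
$$\int_{|\tau-\tau_0|\le T}\|(\eta\psi)_x\|_{L^2}^2\,d\tau\les\rho^{1/2}.$$
By \eqref{KG}, $\eta\psi$ solves the free Klein--Gordon equation with an error $O(1/\rho)$ in $L^2$. Let $e$ be the free solution with the same data at $\tau_0$. Then $\|(\eta\psi-e)_x\|_{L^2}\les T/\rho$ for $|\tau-\tau_0|\le T$. Each Fourier mode of $e$ oscillates with frequency at least $1$. Hence
$$\|e_x(\tau_0)\|_{L^2}^2\les\frac1T\int_{|\tau-\tau_0|\le T}\|e_x\|_{L^2}^2\,d\tau\les\rho^{-1/4}.$$
Summing over dyadic shells gives $\|\psi_x\|_0\les\rho^{-1/8}$.

\emph{The inductive step.} Assume \eqref{Ej}. Then $[1-\Omega^2]_j+[1/r]_j\les\rho^{-1}$. Each term of $F_x$ contains either $\p\Omega$, or a factor of size $\rho^{-2}$, or $\psi_x$ times a factor of size $\rho^{-1}$. So \eqref{prod} gives
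$$\|F\|_j\les\rho^{-1},\qquad \|F_x\|_{j-1}\les\rho^{-1-\delta}.$$
Lemma \ref{gain}, applied to $w=\p^{j-1}\psi_x$, gives $\|\psi_x\|_j\les\rho^{-\delta}$. By Agmon's inequality, $|\p_\tau^i\psi|\les\rho^{-\delta/2}$ on $\{r>\rho\}$ for $i\le j$. The remaining derivative $\p_\tau^{j+1}\psi$ is read off from \eqref{KG}. Thus
$$\|\psi\|_{j+1}\les1,\qquad [\psi]_{j+1}\les\rho^{-\delta/2}.$$

We now use $r\p\phi=\p\psi-\psi\,\p r/r$ and $r^2V(\phi)=\psi^2\,V(\phi)/\phi^2$, where $V(\zeta)/\zeta^2$ is smooth. From \eqref{req} and \eqref{Ray} we get $[\p^2r]_{j-1}\les1$. (For $j=1$ we use here that $\p r$ and $\p\psi$ are bounded.) Hence $[r\p\phi]_j\les\rho^{-\delta/2}$, and \eqref{meq} gives $[m]_{j+1}\les1$. Therefore $[S]_j\les\rho^{-2-\delta}$. By \eqref{Oint} and Minkowski's inequality, $[\p\log\Omega]_j\les\rho^{-1-\delta}$. This is \eqref{Ej} for $j+1$.
\end{proof}

\subsection{Interior bound}

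We return to the coordinates $(a,b)$. In the next statement it is essential that the bounds do not involve $V^{(j+1)}$ away from zero.

\begin{proposition}\label{int}
Every $z\in K_n(V)$ is smooth. Let $j\ge2$, $\varepsilon>0$, and let $Y$ be large. On the strip $|y|\le Y$,
\begin{equation}\label{int1}
\|\phi\|_{C^{j-1}}+\|\Omega\|_{C^j}+\|r\|_{C^{j+1}}\les1,\qquad |\p^j\phi|\les|y|^{-3/4}.
\end{equation}
Moreover, $W=\p_a^{j+1}\psi$ satisfies
\begin{equation}\label{int2}
W_b=-\tfrac14\Omega^2r\,V^{(j+1)}(\phi)\,\phi_a^j+O(|y|^{-3/4}),\qquad W=O(1)\ \text{ on }|y|=Y.
\end{equation}
The required size of $Y$ depends only on $n,j,\varepsilon$ and finitely many derivatives of $V$ on $[-\varepsilon,\varepsilon]$. The constants depend, in addition, only on $Y$ and $\|V\|_{C^{j,1/4}[-n,n]}$.
\end{proposition}

\begin{proof}
Let $v(\cdot)$ be the function of subsection 4.4. We first use $(v(a),v(b))$ as coordinates, and call them $(a,b)$ again. This preserves the parities and \eqref{base}. Let $\Sigma=\{|y|\le Y\}$. By Proposition \ref{ext}, the pure $b$-derivatives of $\psi$, $r$ and $\log\Omega$, of any fixed positive order, are bounded and Lipschitz on $y=Y$.

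We use two classes of functions $f\in W^{i,\infty}(\Sigma)$. We write $f\in\cX^i$ if
$$|\p^kf(s+\sigma,y)-\p^kf(s,y)|\les|\sigma/y|^{1/4}\qquad (k\le i,\ \sigma\in\R),$$
and $f\in\cY^i$ if $|\p^{i+1}f|\les|y|^{-3/4}$ off the axis. These classes are algebras, and they contain $C^{i,1/4}$ and $W^{i+1,\infty}$, respectively. They are stable under $f\mapsto\int_0^1\sigma^2f(s,\sigma y)\,d\sigma$ and under composition with smooth functions. For $i\geq1$, only the $C^{i,1/4}$ norm, respectively the $C^{i+1}$ norm, of the outer function enters. We need two more facts, for $i\geq1$.

\emph{Division.} Let $f$ vanish on the axis. If $f\in W^{i,\infty}$ then $f/y\in\cX^{i-1}$, and if $f\in C^{i,1/4}$ then $f/y\in\cY^{i-1}$. Indeed, $q=f/y=\int_0^1f_y(s,\sigma y)\,d\sigma$ has one derivative less than $f$, and
$$y\,\p_s^{i-k}\p_y^kq=\p_s^{i-k}\p_y^kf-k\,\p_s^{i-k}\p_y^{k-1}q .$$
In the first case the right-hand side is bounded, and we use $\min(1,|\sigma/y|)\le|\sigma/y|^{1/4}$. In the second case it is H\"older continuous with exponent $1/4$ and vanishes on the axis.

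\emph{Transport.} Let $f$ be $\psi$, $r$ or $\log\Omega$. If $f_{ab}\in\cX^{i-1}$ then $f\in C^{i,1/4}$, and if $f_{ab}\in\cY^{i-1}$ then $f\in W^{i+1,\infty}$. Indeed,
$$\p_b^if(s,y)=\p_b^if(s+y-Y,Y)+2\int_y^Y\p_b^{i-1}f_{ab}(s+y-y',y')\,dy'.$$
Thus $\p_b^if$ is Lipschitz along $\p_a$, and has the claimed regularity along $\p_s$. The same holds for $\p_a^if$ by parity. The mixed derivatives of order $i$ are derivatives of $f_{ab}$ of order $i-2$, so they are Lipschitz.

Now suppose that, for some $i\ge2$,
\begin{equation}\label{Ii}
\psi,r\in W^{i,\infty},\qquad \Omega\in W^{i-1,\infty},
\end{equation}
and that $V$ is bounded in $C^{i,1/4}$. By division, $r/y$ and $\phi$ lie in $\cX^{i-1}$. By \eqref{meq}, $\p m=y^2G$ with $G\in\cX^{i-2}$. Integrating from the axis gives $m/y^3\in\cX^{i-2}$. Since $\p(m/y^2)=G-2(m/y^3)\p y$, we also have $m/y^2\in\cX^{i-1}$. Transport in \eqref{Oeq} gives $\Omega\in C^{i-1,1/4}$. Then $r_{ab},\psi_{ab}\in\cX^{i-1}$, and hence $r,\psi\in C^{i,1/4}$.

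We can now repeat these steps with $\cY$ in place of $\cX$. We obtain, in this order,
\begin{equation}\label{half}
\phi,\ m/r^2\in\cY^{i-1},\qquad \Omega\in W^{i,\infty},\qquad r\in W^{i+1,\infty}.
\end{equation}
If $V$ is also bounded in $C^{i+1}$, then $\psi_{ab}\in\cY^{i-1}$, and we get \eqref{Ii} for $i+1$. Starting from \eqref{base}, we conclude that $z$ is smooth. We also conclude that \eqref{half} holds for $i=j$, with the stated dependence of the constants.

The original coordinate is proper time on the axis, that is, the integral of $\Omega$ along the axis. So the change back to the original coordinates has $j+1$ bounded derivatives, and preserves \eqref{half}. This proves \eqref{int1}. Applying $\p_a^j$ to \eqref{psieq} gives the equation in \eqref{int2}.

Finally, near $y=Y$ the function $r$ is bounded in $C^{j+1}$ both in $(a,b)$ and in $(u,v)$, and $|r_u|\approx1$. Hence $u(a)$, like $v(b)$, has $j+1$ bounded derivatives. By Proposition \ref{ext}, $\p^{j+1}\psi$ is bounded on $y=Y$, and by parity on $y=-Y$.
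\end{proof}

In particular, we have the following compactness property:
\begin{equation}\label{compact}
\begin{gathered}
\text{if $V_i\to V$ in $\cV$ and $z_i\in K_n(V_i)$, then a subsequence of $z_i$}\\
\text{converges in $C^\infty(\R^2)$ to an element of $K_n(V)$.}
\end{gathered}
\end{equation}

\section{Main Results}

We first define $\cG$, following \cite{Fort}. Fix a dense sequence $z_k$ in $C^\infty(\R^2;\R^3)$, and consider the countably many closed sets
$$\cN=\{z:\ \|z-z_k\|_{C^i([-i,i]^2)}\le1/i\},\qquad i,k\in\mathbb N .$$
They contain a neighborhood base at every point. By \eqref{compact}, the sets
$$\mathcal B(n,\cN)=\{V\in\cV:\ K_n(V)\cap\cN\ne\emptyset\}$$
are closed, so their boundaries are closed and nowhere dense. Let $\cG$ be the complement of the union of these boundaries. It is a dense $G_\delta$ set. If $V\in\cG$ belongs to $\mathcal B(n,\cN)$, then it belongs to its interior.

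\begin{theorem}\label{rigid}
If $V\in\cG$ and $z\in K_n(V)$, then $\phi$ is constant on the axis.
\end{theorem}

For $z\in K_n(V)$ put $U=|\phi|$. A \emph{tangency} of level $\ell>0$ is a point where $U=\ell$ and $U_b=0$. It has \emph{order} $\nu$ if $U_a\ne0$ and $\p_b^\nu U$ is the first nonzero $b$-derivative there. Such a point is off the axis, since $U_a=U_b$ on the axis. Off the axis, \eqref{psieq} reads
\begin{equation}\label{phieq}
\phi_{ab}=-\frac{r_a}{r}\phi_b-\Omega^2\Big(\frac{r_b}{r\Omega^2}\phi_a+\frac14V'(\phi)\Big).
\end{equation}

\begin{lemma}\label{tang}
Let $V\in\cV$ and $z\in K_n(V)$.
\begin{enumerate}
\item At a tangency where $U_a\ne0$ and $U_{bb}=U_{ab}=0$, we have $U_{abb}\ne0$.
\item For almost every $\ell>0$, all tangencies of level $\ell$ have order $2$ or $3$.
\item If $\phi$ is not constant on the axis, then one of these levels has a tangency of order $2$.
\end{enumerate}
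\end{lemma}

\begin{proof}
(1) The bracket in \eqref{phieq} vanishes at this point, and so does $(r_b/\Omega^2)_b$, by \eqref{Ray}. Differentiating \eqref{phieq} in $b$ gives $\phi_{abb}=r_b^2\phi_a/r^2\ne0$.

(2) By Sard's theorem, almost every $\ell$ is a regular value of $U$, and of its restrictions to the curves $\{U_b=0,\ U_{ab}\ne0\}$ and $\{U_{bb}=0,\ U_{abb}\ne0\}$. Suppose that $U_b=U_{bb}=U_{bbb}=0$ at a point of such a level. By (1), the point lies on one of these curves, and $\p_b$ is tangent to that curve. So it is a critical point of the restriction, which is impossible.

(3) Choose such a level which is attained on the axis. Follow the level curve from the axis with velocity $(-U_b,U_a)/|\p U|$. At the starting point $U_a=U_b\ne0$. If neither $U_a$ nor $U_b$ ever changed sign, then $y$ would move monotonically with speed at least $1/2$. This contradicts $U\les1/|y|$. So $U_b$ changes sign on this curve or on its mirror image. Along a level curve, $U_b$ has a zero of multiplicity $\nu-1$ at a tangency of order $\nu$. Hence the change of sign occurs at a tangency of order $2$.
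\end{proof}

Now we give the proof of Theorem \ref{rigid}.

\begin{proof}
Suppose that the statement fails for some $n$. Let $\mathcal Z$ be the set of triples $(V,z,\ell)$ with $V\in\cG$, $z\in K_n(V)$ and $\ell>0$, with the topology of $\cV\times C^\infty\times\R$.

\emph{Step 1: a stable configuration of tangencies.} By Lemma \ref{tang}, there is a triple whose tangencies all have order $2$ or $3$, with one of order $2$ on some line $a=a_0$. By \eqref{flux}, for all nearby triples the set $\{U=\ell\}$ lies in a fixed strip $|b-a|\le L_0$. The tangencies of our triple are isolated. Choose $L>L_0+1$ such that none of them lies on $|a-a_0|=L$. From now on we count only the finitely many tangencies in the window $|a-a_0|\le L$.

For nearby triples, all tangencies lie near the given ones. There the level curve is a graph $a=\alpha(b)$, which depends continuously on the triple, and the tangencies are the zeros of $\alpha'$. A tangency of order $2$ persists. Near one of order $3$, $\alpha''$ has a unique zero $b_*$. According as $\alpha'(b_*)\alpha'''(b_*)$ is positive, zero or negative, there is no tangency, one of order $3$, or two of order $2$.

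A continuous function on an open set either vanishes identically, or has a strict sign on a smaller nonempty open set. We apply this remark finitely many times, and obtain a nonempty open set $\mathcal O\subset\mathcal Z$ on which the following holds.
\begin{itemize}
\item The tangencies are continuous functions $P_k=(a_k,b_k)$ of the triple, and their number and orders are constant. One of them, $P_1$, has $|a_1-a_0|<1$.
\item Each of the functions $a_k-a_l$ and $b_k-a_l$ is identically zero or nowhere zero.
\end{itemize}

Let $(V,z,\ell)$ now denote a point of $\mathcal O$. Choose neighborhoods $\mathcal W$ of $V$ and $\cN$ of $z$, with $\cN$ in our countable family, and an open interval $J\ni\ell$ with $\inf J>0$. We take them so small that $\mathcal O'=\mathcal Z\cap(\mathcal W\times\cN\times J)$ lies in $\mathcal O$. We also require that any two functions $a_k,a_l$, or $b_k,a_l$, which are not identical have disjoint ranges on $\mathcal O'$. Since $V\in\cG$, we may assume that $\mathcal W\subset\mathcal B(n,\cN)$.

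Fix the first two entries of a triple in $\mathcal O'$, and let the level run through $J$. Then $a_k$ is a smooth function of the level, with derivative $1/U_a\ne0$. Let $\mu_k$ be its inverse, and write $P_k=(a,\beta_k(a))$. Then
\begin{equation}\label{mu}
U_b(a,\beta_k(a))=0,\qquad \mu_k(a)=U(a,\beta_k(a)),\qquad \mu_k'(a)=U_a(a,\beta_k(a)).
\end{equation}
If $P_k$ has order $3$, differentiating the first identity gives $U_{ab}(P_k)=0$. Then $U_{abb}(P_k)\ne0$ by Lemma \ref{tang}.

Let $\cC=\{k:\ a_k\equiv a_1\}$. The functions $\mu_k$, $k\in\cC$, coincide, and we denote them by $\mu$. The only tangencies with level in $J$ on the line $a=a_1$ are the $P_k$ with $k\in\cC$. For each $k\in\cC$ the line $a=b_k$ lies in the window, and one of the following holds on all of $\mathcal O'$:
\begin{enumerate}
\item[(A)] $b_k\equiv a_l$ for some $l$, so that $\beta_k=\mu_l^{-1}\circ\mu$;
\item[(B)] the line $a=b_k$ carries no tangency with level in $J$.
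\end{enumerate}

\emph{Step 2: the perturbation.} Let $\chi\in C_c^\infty(J)$ equal $1$ near $\ell$. Fix $j\ge8$ so large that $\cN$ involves at most $j-2$ derivatives, and that $\mathcal W$ contains a $C^j_{\rm loc}$ neighborhood of $V$ in $\cV$. For $\lambda\in\mathbb N$ put
$$g_\lambda(\zeta)=\lambda^{-j-1/4}\chi(|\zeta|)\cos\big(\lambda|\zeta|-(j+1)\pi/2\big).$$
These even functions vanish near $0$, tend to $0$ in $C^j$, and are bounded in $C^{j,1/4}$. For large $\lambda$ we have $V+g_\lambda\in\cV$. Since $\cG$ is dense, there are $V_\lambda\in\cG\cap\mathcal W$ with $V_\lambda-V-g_\lambda\to0$ in $C^\infty$. Choose $z_\lambda\in K_n(V_\lambda)\cap\cN$.

Proposition \ref{int}, with $\varepsilon<\inf J$ and $Y>L_0$, applies to $z_\lambda$ uniformly in $\lambda$. Along a subsequence, $z_\lambda$ converges in $C^{j-2}_{\rm loc}$ to some $z_*\in K_n(V)\cap\cN$. The description in Step 1 holds for $(V_\lambda,z_\lambda)$ and for $(V,z_*)$. Hence all its nondegeneracy conditions are uniform in $\lambda$, for levels in a compact subset of $J$. With $\sigma=\operatorname{sgn}\phi$, \eqref{int2} gives, for $z_\lambda$,
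\begin{equation}\label{W}
W_b=-\lambda^{3/4}H\cos(\lambda U)+O(|y|^{-3/4}),\qquad H=\tfrac14\sigma\Omega^2r\,\chi(U)\,U_a^j ,
\end{equation}
and $W=O(1)$ at both ends $y=\pm Y$ of each line $a=\text{const}$.

\emph{Step 3: all tangencies on the line see the same wave.} Let $\ell_\lambda\to\ell$, and let $P_k$ and $a_1$ refer to the triple $(V_\lambda,z_\lambda,\ell_\lambda)$. We claim that
\begin{equation}\label{same}
\frac{\sigma W}{r}(P_k)=\mu^{(j+1)}(a_1)+O(1)\qquad\text{for all }k\in\cC .
\end{equation}

Near any $P_l$, the function $U$ is bounded in $C^j$ by \eqref{int1}. By \eqref{phieq}, its mixed derivatives of order $j+1$ are bounded as well. We apply the implicit function theorem to $U_b=0$ if $P_l$ has order $2$, and to $U_{ab}=0$ if it has order $3$. It shows that $\beta_l$ is bounded in $C^{j-1}$. By \eqref{mu}, $\mu_l$ is bounded in $C^j$.

Now let $k\in\cC$, and differentiate the last identity in \eqref{mu} $j$ times. We get
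$$\mu^{(j+1)}=\p_a^{j+1}U+U_{ab}\,\beta_k^{(j)}+O(1)\qquad\text{at }P_k .$$
By \eqref{int1}, $\p_a^{j+1}U=\sigma W/r+O(1)$. So it remains to bound $U_{ab}\beta_k^{(j)}$. This term vanishes if $P_k$ has order $3$. Suppose that it has order $2$. In case (A), $\beta_k=\mu_l^{-1}\circ\mu$ is bounded in $C^j$.

In case (B), the phase in \eqref{W} has no critical point on the line $a=b_k$ within the support of $H$. One integration by parts shows that $W=O(1)$ on this line. By parity, $\p_b^{j+1}\psi(a_k,b_k)=-W(b_k,a_k)$, so $\p_b^{j+1}U(P_k)=O(1)$. Differentiating the first identity in \eqref{mu} $j$ times now gives $U_{bb}\beta_k^{(j)}=O(1)$. This proves \eqref{same}.

\emph{Step 4: the first and the last tangency.} Let $\nu\in\{2,3\}$ be the largest order which occurs in $\cC$. Among the $k\in\cC$ of order $\nu$, let $k_-$ have the smallest $b_k$, and $k_+$ the largest. They may coincide. For the triple $(V,z_*,\ell)$ put
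$$q_\pm=\frac{\p_b^\nu U(P_{k_\pm})}{\nu!}\ne0,\qquad Z_\pm=\frac14\,\Omega^2(P_{k_\pm})\int_0^\infty e^{iq_\pm(\pm\xi)^\nu}d\xi ,$$
and let $p\ne0$ be the common value of $U_a(P_k)$, $k\in\cC$. Each $Z_\pm$ is nonzero, with argument $\pi/(2\nu)$ or $-\pi/(2\nu)$. Hence $Z=Z_-+Z_+\ne0$. We choose $\ell_\lambda\to\ell$ such that $e^{i\lambda\ell_\lambda}Z=|Z|$.

We return to the triple $(V_\lambda,z_\lambda,\ell_\lambda)$, and integrate \eqref{W} along the line $a=a_1$. We do so from $y=-Y$ to $P_{k_-}$, and from $P_{k_+}$ to $y=Y$. Away from the tangencies, the integral of $He^{i\lambda U}$ is $O(\lambda^{-1})$. A tangency inside one of these two segments can occur only if $\nu=3$. It then has order $2$, and contributes $O(\lambda^{-1/2})$.

Near $P_{k_\pm}$ we write $U-\ell_\lambda=q_\pm\xi^\nu$. This change of variable is bounded in $C^2$, and $d\xi/db\to1$ at $\xi=0$. The endpoint stationary phase formula (see e.g. \cite[Ch.~VIII]{Stein}) gives
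$$\frac{\sigma W}{r}(P_{k_\pm})=\pm\lambda^{\frac34-\frac1\nu}\Big(p^j\operatorname{Re}\big(e^{i\lambda\ell_\lambda}Z_\pm\big)+o(1)\Big).$$
Note that the factor $\sigma r$ in $H$ has canceled, whatever its sign. Subtracting, we find
$$\frac{\sigma W}{r}(P_{k_+})-\frac{\sigma W}{r}(P_{k_-})=\lambda^{\frac34-\frac1\nu}\big(p^j|Z|+o(1)\big).$$
The right-hand side is unbounded, while the left-hand side is bounded by \eqref{same}. This contradiction proves the theorem.
\end{proof}

\section{Dispersion}

\begin{proposition}\label{flat}
Let $V\in\cV$ and $z\in K_n(V)$. If $\phi$ is constant on the axis, then $\phi\equiv0$ and $m\equiv0$.
\end{proposition}

\begin{proof}
Put
$$E_+=\frac{\phi_b^2}{2r_b}-\kappa V,\qquad E_-=\frac{\phi_a^2}{2r_a}+\gamma V .$$
From \eqref{req}, \eqref{Ray} and \eqref{phieq} we obtain, for $y>0$,
$$\p_aE_++\p_bE_-=Q:=-\frac{r_ar_b}{r}\Big(\frac{\phi_a}{r_a}+\frac{\phi_b}{r_b}\Big)^2+\frac{\Omega^2m}{4r^2}\Big(\frac{\phi_a^2}{r_a^2}+\frac{\phi_b^2}{r_b^2}\Big)\ge0 .$$
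On the axis $\p\phi=0$, so $E_--E_+=V\ge0$ there. By Proposition \ref{ext}, $E_\pm=O(y^{-2})$ at infinity. Thus $I(s)=\int_0^\infty(E_++E_-)\,dy$ is bounded, and
$$I'(s)\ge2\int_0^\infty Q\,dy .$$
Hence $\int_0^\infty Q\,dy\to0$ along some sequence $s_i\to+\infty$, and along some sequence $s_i\to-\infty$.

By \eqref{flux}, $e(s,y):=\int_0^yr^2|\p\phi|^2dy'\les m$. Therefore
\begin{equation}\label{e}
e(s,Y)^2=2\int_0^Ye\,e_y\,dy\les Y^4\int_0^\infty Q\,dy .
\end{equation}
Since $\p\phi$ is bounded, it follows that $\p\phi(s_i,\cdot)\to0$ in $L^2(0,Y)$ for every $Y$. Since $|\phi|\les1/y$, also $\phi(s_i,\cdot)\to0$ uniformly. So $I(s_i)\to0$ along both sequences. As $I$ is monotone, $I\equiv0$ and $Q\equiv0$. By \eqref{e}, $\phi$ is constant, and hence zero. Then $m\equiv0$ by \eqref{meq}.
\end{proof}

We can now prove Theorem \ref{main}.

\begin{proof}
Let $V\in\cG$. By Theorem \ref{rigid} and Proposition \ref{flat}, every limit in Proposition \ref{limit} has $\phi=m=0$. So $\phi(t,r)$ and $m(t,r)$ tend to $0$ as $t\to\infty$, uniformly for bounded $r$. For large $t$, Lemma \ref{C1} gives $|\phi|\les1/r$ and $m/r\les\min(r^2,1/r)$. Hence $\phi\to0$ and $A\to1$ uniformly in $r$. Finally, for $0<\varepsilon<1$ and large $t$,
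$$0\le\log N\le\int_0^\infty r(\Pi^2+\Phi^2)\,dr\les\varepsilon^2+\varepsilon^{-1}m(t,\varepsilon^{-1})+\varepsilon .$$
Thus $N\to1$ uniformly.
\end{proof}

\section{Nonexistence of oscillatons}

Here we prove Theorem \ref{osc}.

\begin{proof}
(1) A smooth periodic solution with bounded $m$ satisfies \eqref{H}. Indeed, $A\to1$ uniformly as $r\to\infty$, and the rest follows from periodicity and continuity. So in both cases Theorem \ref{main} gives $m(t,r)\to0$. An almost periodic function which tends to $0$ vanishes identically. Thus $m\equiv0$, and \eqref{polar} gives $\phi\equiv0$ and $A\equiv N\equiv1$.

(2) It suffices to show that the property holds in a neighborhood of each $V\in\cG$. If not, there are $V_i\to V$ and corresponding solutions with \eqref{H} for which $\limsup_{t\to\infty}\sup_r|\phi|>\varepsilon$. Recall that $|\phi|\les1/r$. By Proposition \ref{limit} there are a fixed $n$ and $z_i\in K_n(V_i)$ with $|\phi|\ge\varepsilon$ at some point of a fixed compact set. By \eqref{compact}, $K_n(V)$ contains an element with $\phi\not\equiv0$. This contradicts Theorem \ref{rigid} and Proposition \ref{flat}.

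Finally, polynomials are dense in $\cV$. To see this, write $V=\frac12\zeta^2w(\zeta)^2$ with $w$ smooth and $w(0)=1$. Take polynomials $w_i\to w$, which are even if $w$ is even. Then the polynomials $\frac12\zeta^2(w_i(\zeta)^2+1/i)/(w_i(0)^2+1/i)$ lie in $\cV$ and converge to $V$.
\end{proof}

\end{document}
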